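\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ov}{\mathrm{Oval}}

\begin{document}

\title[Ancient ovals as singularity models]{Ancient ovals as singularity models of mean curvature flow}
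\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that blowup limits of the mean curvature flow of closed embedded hypersurfaces need not be selfsimilar. In $\R^{n+1}$, for every $n\ge 3$, this happens already at the first singular time of a Type I flow. Our main result is that the ancient ovals are actual singularity models: after multiplication by a Euclidean factor, all $k$-ovals, and with them all ancient flows with blowdown $\R^k\times S^{n-k}$, appear as limit flows at one singular point of one closed embedded flow. For the oval in $\R^3$ a factor $\R^2$ suffices. The proof rests on a general construction that realizes the unstable manifold of any closed shrinker by limit flows. The flows we construct are not mean convex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Blowup limits of the mean curvature flow are ancient solutions, and much of what is known about singularities comes from classifying ancient solutions. For solutions asymptotic to a cylinder this program is now complete. Concluding a long line of work that includes \cite{ADS,BC,CHH22,CHHW,CDDHS}, Bamler and Lai \cite{BL1,BL2} proved in all dimensions that such a solution is a shrinking cylinder, a translating soliton, or an ancient oval times a Euclidean space. The \emph{ancient ovals} are the compact noncollapsed ancient solutions other than round spheres. They were constructed in \cite{Wh03,HH,DH}. The $k$-ovals, whose blowdown is $\R^k\times S^{n-k}$, were classified independently by Choi, Du and Zhao \cite{CDZ}. Modulo symmetries they form an open $(k-1)$-simplex divided by its permutation group.

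These theorems list the candidates for singularity models, but do not say which candidates occur. Recall that a \emph{limit flow} of $\cM$ at a space-time point $X$ is a limit of parabolic dilations $\lambda_i(\cM-X_i)$ with $X_i\to X$ and $\lambda_i\to\infty$. Cylinders occur at neckpinches, and the bowl soliton occurs at degenerate neckpinches \cite{AV}. The ovals are different, because they are not solitons. If $X_i=X$, then the limit is backwardly selfsimilar by Huisken's monotonicity formula \cite{Hu90}, but there is no such principle for moving centers. B.~Choi, Haslhofer and Hershkovits \cite{CHH21} single out as a fundamental open problem whether all blowup limits are selfsimilar, and ask in particular whether ovals can occur. In the mean convex case the question goes back to conjectures of Ilmanen \cite{Il03} and White \cite{Wh03}.

In this paper we answer the general question negatively in all dimensions $n\geq 3$. We also prove a converse to the classification: up to a Euclidean factor, every solution on the list is a singularity model.

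\subsection{Main results}
We call a flow \emph{selfsimilar} if any two of its time slices differ by a rigid motion and a dilation. This includes all static, shrinking, translating and rotating solutions. Our first result involves only smooth flows.

\begin{theorem}[non-selfsimilar blowup limits]\label{thm-nonsoliton}
For every $n\ge 3$ there is a smooth mean curvature flow $\{M_t\}_{t\in[t_0,0)}$ of closed connected embedded hypersurfaces in $\R^{n+1}$ with $|A|^2\le C/|t|$, and there are times $t_i\to 0$ and points $x_i\in M_{t_i}$, such that
\[
|t_i|^{-1/2}\big(M_{|t_i|t}-x_i\big)\longrightarrow \R^{n-2}\times N_t
\]
locally smoothly for $t\in(-\infty,0)$, where $N_t\subset\R^3$ is an ancient flow of embedded tori that is not selfsimilar.
\end{theorem}

The ovals will appear just after the first singular time. A \emph{continuation} of a smooth flow $\{M_t\}_{t\in[t_0,0)}$ is a unit-regular integral Brakke flow on $[t_0,\infty)$ that agrees with it for $t<0$. The outer and inner flows \cite{HW} are examples. Our results hold for every continuation.

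\begin{theorem}[realization of ancient ovals]\label{thm-ovals}
Let $1\le k\le n-1$. There are an integer $\ell$ and a smooth flow $\{M_t\}_{t\in[t_0,0)}$ of closed connected embedded hypersurfaces in $\R^{\ell+n+1}$, singular at time $0$ only at the origin, with the following property. For every continuation $\cM$, and every ancient unit-regular integral Brakke flow $\cO$ in $\R^{n+1}$ whose blowdown is $\R^k\times S^{n-k}$ with multiplicity one, a rotation of $\R^\ell\times\cO$ is a limit flow of $\cM$ at the space-time origin. In particular, this holds for all $k$-ovals simultaneously.

For $n=2$ one can take $\ell=2$.
\end{theorem}

Thus $\R^2\times\text{oval}$ is a singularity model in $\R^5$. In higher dimensions, the limit flows at a single point can contain a moduli space of arbitrarily large dimension. The flying wing translators are covered as well. The following general statement is the first half of the proof.

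\begin{theorem}[realization of unstable manifolds]\label{thm-unstable}
Let $\Sigma\subset\R^{d+1}$ be a closed connected embedded shrinker, and let $K+1$ be its Morse index for the Gaussian area. There is a smooth flow $\{M_t\}_{t\in[t_0,0)}$ of closed connected embedded hypersurfaces in $\R^{K+d+1}$, singular at time $0$ only at the origin, with the following property. If $N_t$ is any ancient flow such that $e^{\tau/2}N_{-e^{-\tau}}$ converges smoothly and exponentially to $\Sigma$ as $\tau\to-\infty$, then every continuation of $M_t$ has a limit flow at the origin that coincides with $\R^K\times N_t$ for as long as $N_t$ is smooth.
\end{theorem}

The proofs of these theorems are completed in Section \ref{sec-main}.

The difficulty in producing an oval is one of scales. On a thin tube, an inward quadratic bending of size $\eps$ turns into an oval only at a scale that is exponentially small in $1/\eps$. This is beyond the reach of finite order expansions. We avoid the difficulty by taking two limits in succession, which is allowed because the set of limit flows at a point is closed.

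For the first limit we construct a flow whose cross section over $z\in\R^K$ is close to $\sqrt{|z|^{2q}-t}\,\Sigma$. The delay $|z|^{2q}$ keeps the whole flow perturbative until time $0$. At that time we prescribe the unstable modes of the cross sections as functions of $z$. The cross sections then decouple, and a degree argument shows that they leave $\Sigma$ along every unstable trajectory.

For the second limit we construct a shrinker that is a tube around a product of spheres, and whose inward flow collapses onto that product. We perturb this ancient flow by quadratic spherical harmonics. The Jacobi fields of rotations then have a sign, which forces the density to drop at the extinction points. A topological argument on the simplex shows that the resulting ovals fill the moduli space.

\begin{remark}
Our flows have non-cylindrical tangent flows and are not mean convex. We do not decide the selfsimilarity conjecture for mean convex flows, nor whether a compact oval can be a limit flow without any Euclidean factor.

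Closed flows with prescribed tangent flows were constructed by Lee--Zhao \cite{LZ} and Chen--Lee--Sun--Zhao \cite{CLSZ}. These are the closest earlier constructions, and we claim no novelty for the tangent flows of our examples. What is needed here is control far outside the parabolic region $|z|\lesssim\sqrt{|t|}$, and past the singular time. Inside the parabolic region we use Wa\.zewski's shooting method, as in \cite{Ve,AV,LZ}. Ancient flows out of closed shrinkers are obtained as in Choi--Mantoulidis \cite{CM}. The link between density drops and ovals is from \cite{CHH21}, and our normalization by density is the one of \cite{DH}. Topological arguments on the space of ovals appear in \cite{DH,BL2,CDZ}. The explicit eigenfunction on Angenent's torus used in Section \ref{sec-main} was found by Berchenko-Kogan \cite{Be}.
\end{remark}

\section{Preliminaries}

Throughout, a \emph{flow} is a unit-regular integral Brakke flow of hypersurfaces with finite entropy. Unit-regular means that the flow is smooth, with multiplicity one, in a space-time neighborhood of every point of Gaussian density one. We use the metrizable topology of weak convergence of the space-time measures. Under an entropy bound, any sequence of flows has a subsequence that converges to a flow, smoothly near the regular points of the limit \cite{Il94,Wh05,SW}. By a diagonal argument,
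\begin{equation}\label{closed}
\begin{gathered}
\text{the set of limit flows at a point is closed, and is invariant}\\
\text{under space-time translations and parabolic dilations.}
\end{gathered}
\end{equation}
We freely use pseudolocality \cite[Theorem 1.5]{INS} and the interior estimates of \cite{EH}. We write $\Theta(\cM,X,r)$ for the Gaussian density ratio, and $\Theta_j$ for the density of a shrinking cylinder with spherical factor $S^j$. Then $2>\Theta_1>\Theta_2>\dots>1$.

We need the following facts from \cite{ES,Wh00,Wh03,HK} about a closed strictly mean convex hypersurface in $\R^{d+1}$. Its level set flow is a flow in the above sense. It is given by the level sets of a continuous arrival time function, which depends continuously on the initial hypersurface. The singular set has dimension at most $d-1$. Blowup limits are convex, also along a sequence of such flows whose initial data converge smoothly to a strictly mean convex limit. The selfsimilarly shrinking blowup limits are planes, spheres or cylinders of multiplicity one.

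\begin{lemma}[uniqueness of products]\label{lem-product}
Let $\cN=\{N_t\}$ be the level set flow of a closed connected hypersurface, smooth up to and including time $t_1$. Let $K\ge0$, and let $\cM$ be a flow that agrees with $\R^K\times\cN$ on a time interval ending at $t_1$. Then the two flows agree
\begin{enumerate}[(a)]
\item for as long as $\cN$ is smooth;
\item for all later times, if $N_{t_1}$ is strictly mean convex and $\Theta(\cN,(x,t),\sqrt{t-t_1})<2$ whenever $t>t_1$ and $x\in N_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[10.7]{Il94} the support of $\cM$ stays in the level set flow $\R^K\times\cN$. In case (b), all densities of $\cM$ after time $t_1$ are less than $2$, by monotonicity. Suppose that $X\in\operatorname{spt}\cM$ is a regular point of $\R^K\times\cN$. The tangent flows at $X$ are supported in a hyperplane, so by the constancy theorem the density is an integer. Hence it equals $1$, and the two flows agree near $X$.

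Thus $\operatorname{spt}\cM$ meets the regular part of $\R^K\times\cN$ in a nonempty open and closed subset. The regular part is connected, since the singular set has codimension at least two in the domain swept out by $\cN$. The singular set carries no measure, so (b) follows. The density bound also holds for a short time after any smooth time, so the same argument gives (a).
\end{proof}

The next statement collects \cite[Theorems 1.3, 1.4 and 1.9]{BL1} and the properties of the matrix $Q$ established in \cite[Section 7]{BL2}.

\begin{theorem}[classification, {\cite{BL1,BL2}}]\label{thm-BL}
For $1\le k\le n-1$ there is an $O(k)$-invariant and dilation invariant space $\Ov^{n,k}$ of ancient flows in $\R^{n+1}$ with blowdown $\R^k\times S^{n-k}$ that has the following properties.
\begin{enumerate}[(a)]
\item Every ancient flow with this blowdown, of multiplicity one, is either a space-time translate of an element of $\Ov^{n,k}$, or a translating soliton that is a limit of such translates.
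\item There is a homeomorphism $Q$ from $\Ov^{n,k}$ onto the nonnegative symmetric $k\times k$ matrices. It is $O(k)$-equivariant and satisfies $Q(\lambda\cO)=\lambda Q(\cO)$.
\item Each $\cO\in\Ov^{n,k}$ is the product of $\ker Q(\cO)$ with a compact convex flow that shrinks to the origin at time $0$. It is the cylinder if and only if $Q(\cO)=0$.
\end{enumerate}
\end{theorem}

We also use the following consequence of \cite[Theorem 1.4]{SWX}; see also \cite{SX}.

\begin{theorem}[cylindrical asymptotics, {\cite{SWX}}]\label{thm-SWX}
Suppose that the renormalized flow at a point converges locally smoothly to $\R^D\times S^m(\sqrt{2m})$ as $\tau\to\infty$, and let $v$ be its outward graph function. Then, in $L^2$ on compact sets, either $v$ decays at an exponential rate independent of the set, or
\[
\tau v\longrightarrow\tfrac{\sqrt{2m}}{4}\big(|\pi y|^2-2\operatorname{rank}\pi\big)
\]
for a nonzero orthogonal projection $\pi$ of $\R^D$.
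\end{theorem}

Finally, let $\Sigma\subset\R^{d+1}$ be a closed connected embedded shrinker with outward normal $\nu$, so that $H=\frac12\langle x,\nu\rangle$. A renormalized flow $e^{\tau/2}N_{-e^{-\tau}}$ near $\Sigma$ is the normal graph of a solution of
\begin{equation}\label{eq-g}
\partial_\tau g=Lg+\cR_0(g),\qquad L=\Delta_\Sigma-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .
\end{equation}
Here $\cR_0$ is smooth and at least quadratic in $(g,\nabla g,\nabla^2g)$. The operator $L$ is self-adjoint for the Gaussian $L^2$-norm $\|\cdot\|$. We call $\mu$ an eigenvalue if $L\phi=\mu\phi$ for some $\phi\neq0$. Recall that $LH=H$, and that the components of $\nu$ have eigenvalue $\frac12$.

Suppose that $\beta>0$ is not an eigenvalue. Let $\fp_\beta$ be the projection onto the eigenspaces with eigenvalue greater than $\beta$, and set, with parabolic H\"older norms,
\[
\|w\|_\beta=\sup_{\tau\le0}e^{-\beta\tau}\|w\|_{C^{2,1/2}(\Sigma\times[\tau-1,\tau])}.
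\]
Define $\|F\|'_\beta$ in the same way with $C^{0,1/2}$. By eigenfunction expansion and Schauder estimates (cf.\ \cite[Section 3]{CM}), the problem
\begin{equation}\label{eq-linear}
(\partial_\tau-L)w=F,\qquad \fp_\beta w(0)=0
\end{equation}
has, for $\|F\|'_\beta<\infty$, a unique solution with $\|w\|_\beta<\infty$, and $\|w\|_\beta\le C\|F\|'_\beta$. Applying this to the difference of two solutions of \eqref{eq-g} gives:

\begin{lemma}[ancient uniqueness]\label{lem-ancient}
Let $g_1,g_2$ solve \eqref{eq-g} for $\tau\le0$, with $\|g_i\|_\beta<\infty$ and with sufficiently small unweighted $C^{2,1/2}$-norms. If $\fp_\beta g_1(0)=\fp_\beta g_2(0)$, then $g_1=g_2$.
\end{lemma}

\section{Approximate solutions and shadowing}\label{sec-shadow}

Fix $\Sigma$ as above and $K\ge1$, and write points of $\R^K\times\R^{d+1}$ as $(z,x)$. Given a function $T(z)$, put $s=T(z)-t$. For a small function $u(z,\theta,t)$, where $\theta\in\Sigma$, consider the hypersurfaces
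\[
M_t[u]=\big\{\big(z,\sqrt s\,(\theta+u\,\nu(\theta))\big)\big\}.
\]
We use the scale invariant pointwise norms
\[
|u|_j=\sum_{i+i'\le j}s^{i/2}|\partial_z^i\nabla^{i'}u|.
\]
Let $\cJ u$ be the collection of the derivatives $s^{i/2}\partial_z^i\nabla^{i'}u$ with $i+i'\le2$, together with $s^{-1/2}\partial_zT$ and $\partial_z^2T$.

Dilating by $s^{-1/2}$ about a point, we see that the unit normal and $\sqrt s$ times the mean curvature are smooth functions of $\theta$ and $\cJ u$. The velocity is $s^{-1/2}\big(s\partial_tu\,\nu-\frac12(\theta+u\nu)\big)$. Hence $M_t[u]$ moves by mean curvature if and only if
\begin{equation}\label{eq-u}
\cE(u):=s\partial_tu-Lu-\cR(\cJ u)=0 .
\end{equation}
Here $\cR$ is smooth in $\theta$ and $\cJ u$, depends only on $\Sigma$ and $K$, and satisfies
\begin{equation}\label{eq-R}
\cR(\cJ u)=s\Delta_zu+H\Delta_zT+O(|\cJ u|^2).
\end{equation}

We fix $\eps_1>0$ and $b_0<\infty$, depending only on $\Sigma$ and $K$, such that the following holds. If $|\cJ u|,|\cJ\bar u|\le3\eps_1$, then
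\begin{equation}\label{eq-diff}
\cE(u)-\cE(\bar u)=(s\partial_t-\cA)(u-\bar u),
\end{equation}
where $\cA$ is a linear operator that is uniformly elliptic in the scaled derivatives, and for all functions $f$,
\begin{equation}\label{eq-A}
|\cA f|\le(b_0-2)|f|_2,\qquad |(\cA-s\Delta_z-L)f|\le C(|\cJ u|+|\cJ\bar u|)|f|_2 .
\end{equation}
In particular, $b_0$ exceeds all eigenvalues of $L$.

From now on, unless stated otherwise, $T(z)=|z|^{2q}$ with an integer $q\ge2$. The last two entries of $\cJ u$ are then $O(|z|^{q-1})$. For $t\le 0$ set
\begin{equation}\label{eq-zeta}
\varrho=\max\{|z|,\sqrt{-t}\},\qquad \zeta=\varrho^{2q}/s .
\end{equation}
If $0<\varrho\le1$, then $\varrho^{2q}\le s\le2\varrho^2$, and so $\frac12\varrho^{2q-2}\le\zeta\le1$.

We call a pair of exponents $b\ge b_0$, $c\ge0$ \emph{admissible} if $\lambda:=(q-1)b+c/2$ is not of the form $j/2-\mu$, with $j\ge0$ an integer and $\mu$ an eigenvalue of $L$. For given $q$ and $c$, this excludes only a discrete set of $b$.

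\begin{proposition}[shadowing]\label{prop-shadow}
There is $\eps_0=\eps_0(\Sigma,K)\in(0,\eps_1)$ such that the following holds. Let $(b,c)$ be admissible, and let $\bar u$ be smooth on $\{t\le0,\ 0<\varrho\le r_1\}\times\Sigma$. Assume that, for some $\kappa>0$ and all $j$,
\begin{equation}\label{hyp}
|\bar u|_4\le\eps_0,\qquad|\bar u|_j\le C_j\zeta^\kappa,\qquad|\cE(\bar u)|\le\eps_0\zeta^{b+1}\varrho^c .
\end{equation}
Then there are $r_0>0$ and a smooth mean curvature flow $\{M_t\}_{t\in[t_0,0)}$ of closed connected embedded hypersurfaces that equals $M_t[u]$ in $Z=\{|z|\le r_0,\ |x|\le\frac12\}$ and extends smoothly to $t=0$ outside $Z$. Moreover,
\begin{equation}\label{concl}
|u-\bar u|\le\eps_0\zeta^b\varrho^c,\qquad|u|_2\le2\eps_1,\qquad|u|_j\le C_j'\quad\text{for all }j .
\end{equation}
\end{proposition}

By \eqref{concl}, the flow satisfies $|A|^2\le C/|t|$, and at time $0$ it is singular only at the origin. Its tangent flow there is $\R^K\times\sqrt{-t}\,\Sigma$.

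\begin{proof}
Write $W=\zeta^b\varrho^c$ and $v=u-\bar u$. The constants are chosen in the order $\eps_0$, then $R$ and $r_0$, then $\eta$, and finally $t_0=-e^{-\tau_0}$.

\textbf{A barrier.} Where $|z|\ge R\sqrt{-t}$ with $R\geq1$, we have $W=|z|^{2qb+c}s^{-b}$. If also $|z|\le r_0$, then
\[
s\partial_tW=bW,\qquad \sqrt s\,|\partial_zW|+s|\partial_z^2W|\le C(q,b,c)(R^{-1}+r_0)W .
\]
By \eqref{eq-A} we can fix $R$ large and $r_0\le r_1/2$ small such that every operator $\cA$ as in \eqref{eq-diff} satisfies
\begin{equation}\label{barrier}
(s\partial_t-\cA)W\ge W\qquad\text{for }R\sqrt{-t}\le|z|\le r_0 .
\end{equation}
We also arrange that the scaled derivatives $s^{j/2-1}\partial_z^jT$, $1\le j\le4$, have total size at most $\eps_1$ for $|z|\le r_0$.

\textbf{Initial data.} Let $y=z/\sqrt{-t}$ and $\tau=-\log(-t)$. The operator $\cL=\Delta_y-\frac12y\cdot\partial_y+L$ is self-adjoint on the Gaussian space $\cH=L^2(\R^K\times\Sigma)$. Its eigenvalues are $\mu-j/2$, and the corresponding eigenfunctions are polynomials of degree $j$ in $y$. By admissibility, $\cH=\cH_+\oplus\cH_-$, where the eigenvalues lie above and below $-\lambda$, respectively. Let $\fp_\pm$ be the projections. The space $\cH_+$ has finite dimension, and its elements have degree at most $2\lambda+2b=2qb+c$ in $y$. Note that
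\begin{equation}\label{Winner}
W\asymp e^{-\lambda\tau}(1+|y|)^{2qb+c}\qquad\text{for }|y|\le3\tau .
\end{equation}

Let $\chi=\chi(|y|/\tau)$ be a cutoff function that equals $1$ for $|y|\le\tau$ and $0$ for $|y|\ge2\tau$, and set $\psi=\chi v$. We take $v(t_0)=\chi\Phi$ with $\Phi\in\cH_+$. As $\tau_0\to\infty$ we have $\psi(\tau_0)=\Phi+o(\|\Phi\|_\cH)$. So we may use as parameter
\[
\Psi=e^{\lambda\tau_0}\fp_+\psi(\tau_0),\qquad\|\Psi\|_\cH\le\eta .
\]
By \eqref{Winner}, $|v(t_0)|\le C\eta W$. Moreover $\sup|v(t_0)|_j\to0$ for each $j$ as $\tau_0\to\infty$.

To close up the hypersurface, take a smooth closed convex hypersurface in $\R^K\times\R$ that meets $\{|z|\le1,\ |x_1|\le1\}$ exactly in the flat disc $\{x_1=0\}$. Its normal bundle in $\R^{K+d+1}$ is trivial. Form the tube around it whose cross section is a fixed small multiple of $\Sigma$. Over the part $|z|\le r_0$ of the disc, replace the tube by $M_{t_0}[\bar u+v]$. Over $r_0\le|z|\le2r_0$, interpolate the scale and the graph function. Let $M_t$ be the flow of the resulting closed connected embedded hypersurface.

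Outside $Z\cap\{|z|\le r_0/4\}$ the initial data converge smoothly as $t_0\to0$, uniformly in $\Psi$. By pseudolocality and interior estimates, the flow outside $Z\cap\{|z|\le r_0/2\}$ differs from its initial data by $o(1)$ in every $C^j$, as long as it exists and $t<0$. In particular, $|v|\le\eps_0W$ and $|v|_2\le\eps_1/2$ for $r_0/2\le|z|\le r_0$.

\textbf{Pointwise estimates.} Set $m_\pm=e^{\lambda\tau}\|\fp_\pm\psi\|_\cH$. Consider an interval $[\tau_0,\tau_1]$ on which the flow is smooth, has the form $M_t[u]$ in $Z$, and satisfies
\begin{equation}\label{boot}
|v|_2\le\eps_1,\qquad m_-\le\eta,\qquad m_+\le\eta .
\end{equation}
All constants below are independent of $\tau_0$, $\tau_1$ and $\eta\leq 1$. Interior estimates at scale $\sqrt s$, which hold up to the initial time, give $|u|_j\le C_j'$ for all $j$. Here $C_3'$ depends only on $\Sigma$ and $K$.

By \eqref{eq-diff} we have $(s\partial_t-\cA)v=-\cE(\bar u)$. On $|y|\le 2R$ the right hand side is $o(e^{-\lambda\tau})$. So the local $L^2$ to $L^\infty$ estimate, \eqref{boot} and the initial bound give $|v|\le(C\eta+o(1))e^{-\lambda\tau}$ for $|y|\le R$. Choose $\eta$ so small that, for large $\tau_0$, we have $|v|\le\eps_0W$ both there and at time $t_0$. Since $|\cE(\bar u)|\le\eps_0W$, the maximum principle and \eqref{barrier} yield
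\begin{equation}\label{vW}
|v|\le\eps_0W\le\eps_0\qquad\text{for }|z|\le r_0 .
\end{equation}
Interpolating with the $C^3$ bound gives $|v|_2\le C(\Sigma,K)\eps_0^{1/3}$ for $|z|\leq r_0/2$. We choose $\eps_0$ so that this is at most $\eps_1/2$.

\textbf{Shooting.} Interpolating between \eqref{vW} and the higher derivative bounds, and using \eqref{Winner}, we get $|v|_2\le C_\gamma e^{-(\lambda-\gamma)\tau}$ on $|y|\le2\tau$, for every $\gamma>0$. On this set $\zeta$, $|\cJ\bar u|$, $|\cJ u|$ and $se^\tau-1$ decay at a fixed exponential rate. The derivatives of $\chi$ contribute $O(e^{-\tau^2/9})$ in $\cH$. Hence \eqref{eq-A} and \eqref{hyp} give
\[
\|(\partial_\tau-\cL)\psi\|_\cH\le Ce^{-(\lambda+\kappa_1)\tau}
\]
for some $\kappa_1>0$. If $\kappa_2>0$ is the distance from $-\lambda$ to the spectrum of $\cL$, it follows that
\[
m_+'\ge\kappa_2m_+-Ce^{-\kappa_1\tau},\qquad m_-'\le-\kappa_2m_-+Ce^{-\kappa_1\tau}.
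\]
For large $\tau_0$ we conclude that $m_-\le\eta/2$, and that $m_+'>0$ whenever $m_+=\eta$.

Thus the flow stays smooth and satisfies \eqref{boot} until $m_+$ reaches $\eta$, and it crosses this value transversally. Suppose that this happens at a finite time for every $\Psi$. Then that time is continuous in $\Psi$, and the value of $e^{\lambda\tau}\fp_+\psi$ at that time defines a retraction of the ball $\{\|\Psi\|_\cH\le\eta\}$ onto its boundary. This is impossible. Hence, for some $\Psi$, the estimates above hold for all $t<0$.
\end{proof}

We now construct the two approximate solutions to which Proposition \ref{prop-shadow} (shadowing) will be applied.

\begin{proposition}[approximate solutions]\label{prop-approx}\leavevmode
\begin{enumerate}[(a)]
\item Let $G\subset O(d+1)$ be a closed subgroup preserving $\Sigma$, and let $\phi_1,\dots,\phi_K$ be $G$-invariant eigenfunctions with eigenvalues $\mu_i>0$. Let $q\ge4$, and let $p_i$ be the odd integer in $[2q\mu_i+3,2q\mu_i+5)$. For any $b,c$ there is a $G$-invariant $\bar u$ satisfying \eqref{hyp} such that $f_z=\bar u(z,\cdot,0)$ obeys, in every $C^j(\Sigma)$,
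\begin{equation}\label{fz}
f_z=\sum_{i=1}^K\frac{z_i^{p_i}}{|z|^{2q\mu_i}}\,\phi_i+o(|z|^5),\qquad\partial_zf_z=O(|z|).
\end{equation}
\item Let $q=2$ and $c=0$. Let $\mu\ge1$ be the largest integer eigenvalue of $L$, and let $L\phi=\mu\phi$. For any $b$ there is $\bar u$ satisfying \eqref{hyp} such that
\begin{equation}\label{ubarb}
\bar u=\delta(T/s)^\mu\phi+\sum_{j\ge2}(T/s)^{j\mu}h_j+O(\varrho^{1/2}),
\end{equation}
where $\delta>0$, the sum is finite, and $h_j\in C^\infty(\Sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with finite sums of \emph{terms} $z^Is^{-\gamma}(\log s)^jf(\theta)$. Here $I$ is a multi-index, $\gamma\in\R$, $j\ge0$, and $f$ is a smooth function or tensor on $\Sigma$. To a term we assign the orders
\[
\omega=|I|-2q\gamma,\qquad\iota=|I|-2\gamma .
\]
Both are additive under products, and $\omega\le q\iota$. The operator $\partial_z$ lowers $\omega$ by $1$ and lowers $\iota$ by at most $1$. Multiplication by $\sqrt s$ raises $\omega$ by $q$ and $\iota$ by $1$. So each scaled $z$-derivative raises $\omega$ by $q-1$ and does not lower $\iota$. The entries $s^{-1/2}\partial_zT$ and $\partial_z^2T$ of $\cJ u$ have $\omega\ge q-1$ and $\iota\ge2q-2$.

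For fixed $I$ and $\gamma$, the operator $s\partial_t-L$ acts on polynomials in $\log s$ with coefficients in $C^\infty(\Sigma)$ as $\gamma-L-\partial/\partial(\log s)$. It is invertible on the orthogonal complement of $\ker(\gamma-L)$, and on that kernel integration gives a right inverse. We obtain a right inverse $S$ that preserves $I$ and $\gamma$ and commutes with the symmetries of $\Sigma$. It creates no logarithms unless $\gamma$ is an eigenvalue.

Let $\Lambda$ be a large integer, and let $\cR_\Lambda$ be the Taylor polynomial of $\cR$ of degree $\Lambda$. Put
\[
u_0=\sum_iz_i^{p_i}s^{-\mu_i}\phi_i\quad\text{in case (a)},\qquad u_0=\delta(T/s)^\mu\phi\quad\text{in case (b)} .
\]
Define $u_{i+1}=u_0+S\cR_\Lambda(\cJ u_i)$ and $\bar u=u_\Lambda$. Since $(s\partial_t-L)u_0=0$, we have
\begin{equation}\label{error}
\cE(\bar u)=\cR_\Lambda(\cJ u_{\Lambda-1})-\cR_\Lambda(\cJ u_\Lambda)+O(|\cJ\bar u|^{\Lambda+1}).
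\end{equation}
By \eqref{eq-R}, the difference $\cR_\Lambda(\cJ u_i)-\cR_\Lambda(\cJ u_{i-1})$ consists of $s\Delta_z(u_i-u_{i-1})$ and of products of an entry of $\cJ u_i-\cJ u_{i-1}$ with at least one entry of $\cJ u_i$ or $\cJ u_{i-1}$.

In case (a), all entries have $\omega\ge3$. Hence $u_1-u_0$ has $\omega\ge6$, and the lowest value of $\omega$ in $u_{i+1}-u_i$ grows by at least $3$ at each step. Since $|z|\le s^{1/2q}$, a term is $O(s^{\omega/2q}|\log s|^j)$. Therefore $|\bar u|_j\le C_js^{1/q}$ and $|\cE(\bar u)|\le Cs^{\Lambda/q}$. As $s\le2\varrho^2\le C\zeta^{1/(q-1)}$, we obtain \eqref{hyp} for $\Lambda$ large and $r_1$ small. Setting $s=|z|^{2q}$ gives \eqref{fz}.

In case (b), all entries have $\iota\ge2$ and an integer order $\omega\ge0$. So the lowest value of $\omega+\iota$ in $u_{i+1}-u_i$ grows by at least $2$ at each step. Since $\omega\le2\iota$, the explicit terms in \eqref{error} have $\iota\ge2\Lambda/3$.

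The terms with $\omega=0$ arise without any $z$-derivative. By induction they add up to a polynomial in $\delta(T/s)^\mu$ with no constant term, with linear coefficient $\phi$, and with coefficients independent of $\delta$. No logarithms appear in it, because $2\mu,3\mu,\dots$ are not eigenvalues. For $\delta\le1$, a term with $\omega=0$ is therefore bounded by $C\delta\zeta^{\iota/2}$. For a term with $\omega\ge1$, the inequality $\varrho^2\le2\zeta$ gives
\[
|z^Is^{-\gamma}(\log s)^j|\le C\varrho^\omega\zeta^\gamma|\log\varrho|^j\le C\varrho^{1/2}\zeta^{(\iota-1)/2}.
\]
This proves \eqref{ubarb}, and shows that
\[
|\bar u|_j\le C_j(\delta+\varrho^{1/2})\zeta^{1/2},\qquad|\cE(\bar u)|\le C(\delta+\varrho^{1/2})\zeta^{\Lambda/3-1/2}.
\]
We obtain \eqref{hyp} by choosing first $\Lambda$ large, and then $\delta$ and $r_1$ small.
\end{proof}

\section{Existence with prescribed limit flows}

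In this section we prove an equivariant version of Theorem \ref{thm-unstable}. Let $G\subset O(d+1)$ be a closed subgroup preserving $\Sigma$, and suppose that $\beta\in(0,1)$ is not an eigenvalue. Let $E$ be the span of the $G$-invariant eigenfunctions with eigenvalue greater than $\beta$. Then $H\in E$.

\begin{theorem}[existence with prescribed limit flows]\label{thm-prescribed}
Suppose that $K=\dim E-1\ge1$. There is a flow in $\R^{K+d+1}$ as in Proposition \ref{prop-shadow} with the following property. Let $\cM$ be a continuation of it, and let $\cN$ be the ancient flow given by a $G$-invariant solution $g_*$ of \eqref{eq-g} with $\|g_*\|_\beta<\infty$. Then some limit flow of $\cM$ at the origin coincides with $\R^K\times\cN$ for as long as $\cN$ is smooth.
\end{theorem}

\begin{proof}
Complete $H/\|H\|$ to an orthonormal basis of $E$ by eigenfunctions $\phi_1,\dots,\phi_K$. Let $C_0=C_0(\Sigma,K)$ be the constant in \eqref{compare} below, and fix an integer
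\begin{equation}\label{qlarge}
q\ge4+6C_0/\beta .
\end{equation}
Apply Proposition \ref{prop-approx}(a) and Proposition \ref{prop-shadow}, with $c=q$ and an admissible $b$. This defines the flow.

If $\cN$ is a time translate of the shrinking $\Sigma$, then a translate of a tangent flow has the required property. So assume that it is not. By \eqref{closed} we may shift $\tau$ so that $g_*$ is as small as we wish for $\tau\le0$. Then $\delta=\|\fp_\beta g_*(0)\|$ is small, and it is positive by Lemma \ref{lem-ancient} (ancient uniqueness).

\textbf{The exit map.} Put $f_0=0$. For small $(z,\sigma)\in\R^K\times\R$, let $g_{z,\sigma}$ be the solution of \eqref{eq-g} whose graph at $\tau=0$ is $e^\sigma\operatorname{graph}(f_z)$. It is $G$-invariant. By \eqref{fz},
\begin{equation}\label{g0}
g_{z,\sigma}(0)=2\sigma H+\sum_ia_i(z)\phi_i+o(|\sigma|+|a(z)|),
\end{equation}
where $a_i(z)$ has the sign of $z_i$, and $C^{-1}|z|^5\le|a(z)|\le C|z|^3$.

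As long as $g=g_{z,\sigma}$ is small in $C^2$, all its derivatives are bounded. Interpolation then gives $\|g\|_{C^4}\le C\|g\|^{3/4}$, and hence $\|\cR_0(g)\|\le C\|g\|^{3/2}$. So $m_+=\|\fp_\beta g\|$ and $m_-=\|g-\fp_\beta g\|$ satisfy
\[
m_+'\ge(\beta+\kappa)m_+-C\|g\|^{3/2},\qquad m_-'\le(\beta-\kappa)m_-+C\|g\|^{3/2},
\]
where $\kappa>0$ is the distance from $\beta$ to the spectrum.

By \eqref{g0}, there is $\sigma_0>0$ such that initially $m_-<m_+<\delta$ whenever $|z|,|\sigma|\le\sigma_0$ and $(z,\sigma)\ne0$. Since $\delta$ is small, the inequalities $m_-\le m_+$ and $m_+'\ge\beta m_+$, and with them the $C^2$ bound, persist while $m_+\le\delta$. Thus $m_+$ reaches $\delta$ at a finite time $\tau_{z,\sigma}$, which is continuous in $(z,\sigma)$, and
\begin{equation}\label{growth}
\|g_{z,\sigma}(\tau)\|\le2\delta e^{\beta(\tau-\tau_{z,\sigma})}\qquad\text{for }0\le\tau\le\tau_{z,\sigma}.
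\end{equation}

For $0<r\le\sigma_0$, consider the map $(z,\sigma)\mapsto\fp_\beta g_{z,\sigma}(\tau_{z,\sigma})$ from the boundary of $B_r^K\times[-\sigma_0,\sigma_0]$ to the sphere of radius $\delta$ in $E$. Along the flow it is homotopic in $E\setminus\{0\}$ to $\fp_\beta g_{z,\sigma}(0)$. By \eqref{g0}, for small $\sigma_0$, the latter is homotopic to the linear isomorphism $\sigma H+\sum z_i\phi_i$. So the map has degree $\pm1$. Hence there is $(z_r,\sigma_r)$ on this boundary whose solution $g_r$ and exit time $\tau_r$ satisfy
\[
\fp_\beta g_r(\tau_r)=\fp_\beta g_*(0).
\]

Let $r\to0$. Suppose that $\sigma_r\to\sigma\ne0$ along a subsequence. The graphs of $g_{0,\sigma}$ are dilations of $\Sigma$, and $g_{0,\sigma}$ extends to an ancient solution of order $e^\tau$. By continuity and Lemma \ref{lem-ancient}, $g_*$ is a shift of $g_{0,\sigma}$. Then $\cN$ is a time translate of the shrinking $\Sigma$, which we excluded.

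Therefore $\sigma_r\to0$. Consequently $|z_r|=r$ for small $r$, and $\tau_r\to\infty$. By \eqref{g0} and \eqref{growth},
\begin{equation}\label{exit}
\tau_r\le6\beta^{-1}|\log r| .
\end{equation}
By \eqref{growth} and linear interior estimates, every limit of $g_r(\tau_r+\cdot)$ has finite norm $\|\cdot\|_\beta$. So Lemma \ref{lem-ancient} shows that $g_r(\tau_r+\cdot)\to g_*$.

\textbf{Decoupling of the cross sections.} Put $\lambda_r=e^{\sigma_r}r^{-q}$ and $X_r=((z_r,0),\lambda_r^{-2})$. Let $\bar M_\tau$ be the renormalized flow of $\lambda_r(\cM-X_r)$, with coordinate $y$ on $\R^K$. Its time $\tau=0$ corresponds to $t=0$, at which $\cM$ is regular away from the origin by unit-regularity.

Let $R=1/r$. If $|y|\le R$, then $|z-z_r|\le Cr^{q-1}$, and hence $T(z)/T(z_r)=1+O(r^{q-2})$. By \eqref{concl} and \eqref{fz}, $\bar M_0\cap B_R$ is therefore the graph over $\R^K\times\Sigma$ of a function $w$ that has bounded derivatives of all orders and satisfies $|w-g_r|\le Cr^{q-2}$.

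Pseudolocality provides $\delta_1>0$ and $R_*<\infty$ with the following property. If $\bar M_\tau$ is regular in $B_{R'}$, where $R'\ge2R_*$, and is a graph of $C^3$-norm at most $\delta_1$ there, then during $[\tau,\tau+1]$ the flow is regular and a graph of $C^2$-norm at most $\eps_1$ in $B_{R'-R_*}$. Indeed, after recentering, counterexamples with $\delta_1\to0$ and $R_*\to\infty$ would converge to the empty flow or to a translate of the shrinking $\R^K\times\Sigma$. The convergence is in $C^2$ for a short time by \cite{INS}, and afterwards by Lemma \ref{lem-product}(a) and local regularity. We take $\delta$ so small that $\|g_r\|_{C^3}\le\frac12\min\{\delta_1,\eps_1\}$ on $[0,\tau_r]$.

Set $R_j=R-j\sqrt R$. We claim that, for small $r$ and all integers $0\le j\le\tau_r$, the flow is a graph of $C^2$-norm at most $\eps_1$ in $B_{R_j}$ during $[0,j]$. This holds for $j=0$. Assume it for some $j$.

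By \eqref{eq-diff} with $T=0$, the function $w-g_r$ is annihilated by $\partial_\tau+\frac12y\cdot\partial_y-\cA$. The function $e^{\langle y\rangle}$, where $\langle y\rangle=\sqrt{1+|y|^2}$, is radially increasing, and its first two derivatives are bounded by a multiple of itself. So by \eqref{eq-A} there is $C_0=C_0(\Sigma,K)$ such that $e^{C_0\tau}$ and $e^{C_0\tau+\langle y\rangle}$ are supersolutions. The maximum principle on $\{|y|\le R_j-1\}$ gives
\begin{equation}\label{compare}
|w-g_r|\le Ce^{C_0\tau}\big(r^{q-2}+e^{\langle y\rangle-R_j}\big)\qquad\text{for }\tau\le j .
\end{equation}
By \eqref{qlarge} and \eqref{exit}, the right hand side is $O(r)$ for $|y|\le R_j-\frac12\sqrt R$. Interior estimates and interpolation show that $w(j)$ has $C^3$-norm at most $\delta_1$ on a slightly smaller ball. The previous paragraph now gives the claim for $j+1$.

Apply \eqref{compare} with $j=\lfloor\tau_r\rfloor$, noting that $R_j\geq R/2$. It shows that any limit of $e^{\tau_r/2}\lambda_r(\cM-X_r)$ as $r\to0$ agrees with $\R^K\times\cN$ at very negative times. This is a limit flow at the origin. Lemma \ref{lem-product}(a) (uniqueness of products) completes the proof.
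\end{proof}

\section{Collapsing tubes and the moduli space of ovals}\label{sec-tubes}

Fix $1\le k\le n-1$ and put $m=n-k$. We now find a shrinker whose unstable manifold generates all $k$-ovals.

For a large integer $p>k$, let $G_0=O(p+1)^{m+1}$ act on $\R^{d+1}=(\R^{p+1})^{m+1}$. Splitting each factor as $\R^p\times\R$, we write
\[
\R^{d+1}=\R^D\times P,\qquad D=(m+1)p,\qquad P\cong\R^{m+1}.
\]
Let $P_+\subset P$ be the open positive orthant. Let $y_1,\dots,y_D$ be the coordinates of $\R^D$, with $y_1,\dots,y_k$ in the first factor. Let $\rho_i$ be the last coordinate of the factor that contains $y_i$. We use the rotation fields, their Jacobi fields, and the wedges
\[
V_i=\rho_i\partial_{y_i}-y_i\partial_{\rho_i},\qquad J_i=\langle V_i,\nu\rangle,\qquad\cW_i=\{y_i>0,\ \rho_i>0\}.
\]
For $a\in[0,\infty)^k$ we set $a_i=0$ for $i>k$.

\begin{proposition}[collapsing tubes]\label{prop-tubes}
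For $p$ large there are a closed connected embedded shrinker $\Sigma\subset\R^{d+1}$, a time $t_1$, and ancient flows $\cN^a$ for small $a\in[0,\infty)^k$, whose renormalized flows converge exponentially to $\Sigma$ as $\tau\to-\infty$, such that:
\begin{enumerate}[(i)]
\item $\cN^a$ is smooth and depends continuously on $a$ in $C^\infty$ up to time $t_1$. Afterwards it is the level set flow, and it satisfies the hypotheses of Lemma \ref{lem-product}(b).
\item $\cN^0$ is $G_0$-invariant and smooth until a time $T_0$, when it collapses onto the orbit of a point $x_0\in P_+$. Its tangent flow at $(x_0,T_0)$ is the shrinking $\R^D\times S^m$.
\item $\cN^a$ is invariant under reflection in the walls of each $\cW_i$. If $a_i=0$, it is invariant under the flow of $V_i$. If $a_i>0$, then $J_i>0$ in $\cW_i$ until the first singular time.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{The shrinker.} Let $R_1,\dots,R_{m+1}$ be the norms of the components of a point in the factors $\R^{p+1}$. Write $R_j=\sqrt{2p}+\xi_j$ and $h=(2p)^{-1/2}$. A $G_0$-invariant hypersurface with profile $\Gamma\subset P_+$ has mean curvature $H_\Gamma+\sum_jp\nu_j/R_j$. So under the renormalized flow the profile moves with outward speed
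\begin{equation}\label{profile}
-H_\Gamma+\sum_j\Big(\frac{R_j}2-\frac p{R_j}\Big)\nu_j=-H_\Gamma+\sum_j\frac{1+h\xi_j/2}{1+h\xi_j}\,\xi_j\nu_j .
\end{equation}
For $h=0$ this is the mean curvature flow in similarity variables, and the sphere $|\xi|=\sqrt m$ is stationary. The linearization there is $\Delta+2$, with eigenvalues $2,1,-2/m,\dots$. It is invertible, so the implicit function theorem gives a nearby stationary profile $\Gamma_h$ for small $h$. We take $\Sigma=G_0\cdot\Gamma_h$.

\textbf{Round collapse.} We claim that, if $h$ is small, then the graph over $\Gamma_h$ of any negative function with small $C^{2,1/2}$-norm shrinks under \eqref{profile} to a round point in finite time.

Consider a sequence of such initial data for which $h$ and the norm tend to $0$. The flows stay inside $\Gamma_h$. By the avoidance principle, their distance from $\Gamma_h$ grows at least like $e^{\tau/2}$. So there is a first time at which the $C^2$-norm of the graph function reaches a fixed small value, and these times tend to infinity. A subsequence of the profiles at these times converges smoothly to a strictly convex hypersurface in $\{|\xi|\le\sqrt m\}$ other than the boundary sphere. Under \eqref{profile} with $h=0$, this limit immediately moves into the open ball. By \cite{Hu84,GH} it then shrinks to a round point in finite time. Thus, late in the subsequence, our flows become arbitrarily close, after scaling, to arbitrarily small round spheres.

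At a small scale $r$, the drift in \eqref{profile} has size $O(r)$ after scaling. Fix a small $\eps>0$. By \cite{Hu84,GH} and compactness, a profile that is $\eps$-close to a round sphere of small radius $r$ stays uniformly convex until it is again $\eps$-close to a round sphere, of radius between $r/C$ and $r/2$. Iterating, the profile shrinks to a point. Its tangent flows there are compact convex shrinkers, hence round spheres. This proves the claim.

\textbf{The family.} Let
\[
Y_a=-\sum_{i=1}^ka_i\Big(\frac{y_i^2}{R_1^2}-\frac1{p+1}\Big),
\]
which is a spherical harmonic of degree two on the first factor. If $f$ is $G_0$-invariant, then
\[
L(fY_a)=\big(Lf-2(p+1)R_1^{-2}f\big)Y_a .
\]
Let $\varphi_0,\varphi_1>0$ be the principal eigenfunctions of $L$ and of $L-2(p+1)R_1^{-2}$ on invariant functions, with eigenvalues $\mu_0>\mu_1$. As $p\to\infty$, these operators converge to $\Delta+2$ and $\Delta+1$. We fix $p$ so large that $\mu_1>0$ and the claim above holds.

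Choose $\beta'\in(\mu_1,2\mu_1)$ that is not an eigenvalue. For small $\delta>0$ and $a$, the contraction principle and \eqref{eq-linear} give a solution of \eqref{eq-g} of the form
\begin{equation}\label{ga}
g_a=-\delta e^{\mu_0\tau}\varphi_0+e^{\mu_1\tau}\varphi_1Y_a+w_a,\qquad\|w_a\|_{\beta'}\le C(\delta+|a|)^2,
\end{equation}
with $\fp_{\beta'}w_a(0)=0$. It depends continuously on $a$. By uniqueness of the fixed point, it is invariant under every element of $G_0$ that fixes $Y_a$. Let $\cN^a$ be the corresponding flow.

We have $g_0(0)=-\delta\varphi_0+O(\delta^2)<0$. So the claim gives (ii) for a fixed small $\delta$. For $t_1$ close to $T_0$, the slice $N^0_{t_1}$ is strictly mean convex. Its Gaussian areas, with any center and any scale up to $2\sqrt{T_0-t_1}$, are at most $\Theta_m+o(1)<2$. By continuity, (i) holds for small $a$.

The symmetries in (iii) are those of $Y_a$. Suppose that $a_i>0$. By \eqref{ga} and interior estimates, $e^{-\mu_1\tau}V_ig_a$ converges smoothly to $-2a_i\varphi_1y_i\rho_i/R_1^2$ as $\tau\to-\infty$. Both functions are odd in $y_i$ and in $\rho_i$, so their quotients by $y_i\rho_i$ converge uniformly. Since $J_i$ is a negative multiple of $V_ig_a$, it is positive in $\cW_i$ at very negative times. It solves
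\begin{equation}\label{jacobi}
\partial_tJ_i=\Delta J_i+|A|^2J_i
\end{equation}
and vanishes on $\partial\cW_i$. So it stays positive in $\cW_i$ while the flow is smooth.
\end{proof}

The proof of the next proposition uses only properties (i)--(iii).

\begin{proposition}[ovals from tubes]\label{prop-ovals}
For every $\cO\in\Ov^{n,k}$, a rotation of $\R^{D-k}\times\cO$ is a limit of translated and dilated copies of the flows $\cN^a$.
\end{proposition}

\begin{proof}
By compactness and Lemma \ref{lem-product} (uniqueness of products) with $K=0$, the flow $\cN^a$ depends continuously on $a$ for all times.

\textbf{Extinction points.} Let $U_a$ be the arrival time of $\cN^a$ in the domain bounded by $N^a_{t_1}$, extended by $t_1$ outside, and let $T_a=\max U_a$. By \cite{ES}, $U_a$ is the uniform limit as $\eps\to0$ of the smooth solutions $U\ge t_1$ of
\[
\operatorname{div}\frac{\nabla U}{\sqrt{\eps^2+|\nabla U|^2}}=-\frac1{\sqrt{\eps^2+|\nabla U|^2}},\qquad U=t_1\ \text{ on }N^a_{t_1}.
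\]
These solutions inherit the symmetries in (iii). The function $V_iU$ solves a linear elliptic equation without zeroth order term. It vanishes on $\partial\cW_i$, and it equals $-|\nabla U|J_i\le0$ on $N^a_{t_1}\cap\cW_i$. By the maximum principle, $V_iU\le0$ in $\cW_i$. Hence $U_a$ is nonincreasing along $V_i$ in $\cW_i$, and so
\begin{equation}\label{Jsign}
J_i\ge0\quad\text{at all regular points of $\cN^a$ in }\cW_i,\qquad1\le i\le D .
\end{equation}

Reflecting a maximum point of $U_a$, and moving it along the fields $-V_i$ until all $y_i$ vanish, we find a maximum point $x\in\overline{P_+}$. Let $\mathcal X$ be the set of all such pairs $\xi=(a,x)$. By (ii), $(x,T_a)\to(x_0,T_0)$ as $a\to0$. We write
\[
\cN^\xi=\cN^a-(x,T_a),\qquad\Theta_\xi(r)=\Theta(\cN^\xi,0,r).
\]
The flow $\cN^\xi$ is empty for $t>0$, contains the origin in its support, and is invariant under the reflections $y_i\mapsto-y_i$. By (ii),
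\begin{equation}\label{upper}
\lim_{r\to0}\lim_{a\to0}\Theta_\xi(r)=\Theta_m .
\end{equation}

\begin{claim}[necks]\label{claim-neck}
For every $\eps>0$ there is $\eta>0$ such that the following holds for all sufficiently small $a$. If $r\le\eta$ and $\Theta_\xi(\eta r)\ge\Theta_m-\eta$, then $r^{-1}\cN^\xi$ is $\eps$-close in $C^{\lfloor1/\eps\rfloor}$ on $B_{1/\eps}\times[-2,-1]$ to the shrinking cylinder with axis $\R^D$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-neck}]
Let $\eta\to0$, and let $a\to0$ sufficiently fast. By \eqref{upper}, the density ratios at the scales between $\eta r$ and $\sqrt\eta$ tend to $\Theta_m$. So every limit of $r^{-1}\cN^\xi$ is a shrinker of density $\Theta_m$, that is, a cylinder with a $D$-dimensional axis. By reflection symmetry, each $\partial_{y_i}$ lies in this axis or is orthogonal to it. Hence the axis is either $\R^D$ or at a definite distance from $\R^D$.

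The hypothesis also holds at all scales in $[r,\eta]$. At scale $\eta$ the axis is $\R^D$, by (ii). By continuity in the scale, it is $\R^D$ throughout.
\end{proof}

\begin{claim}[density drop]\label{claim-drop}
If $a\ne0$ is small, then $\Theta_\xi(0+)\le\Theta_{m+1}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-drop}]
Otherwise the density is $\Theta_m$, by \eqref{upper}. Then Claim \ref{claim-neck} (necks), with a fixed small $\eps$, applies at all scales below $\eta$. Since the tangent flows are reflection symmetric cylinders, the renormalized flow of $\cN^\xi$ converges to $\R^D\times S^m(\sqrt{2m})$. Let $v$ be its graph function, and let $y$ now denote the renormalized coordinate. On compact sets we have, for $1\le i\le D$,
\begin{equation}\label{Jv}
J_i=-\big(\rho_i(x)+o(1)\big)\partial_{y_i}v+O(e^{-\tau/2}),\qquad\rho_i(x)>0 .
\end{equation}

Suppose that the second alternative of Theorem \ref{thm-SWX} (cylindrical asymptotics) holds. By \eqref{Jsign} and \eqref{Jv} we have $\partial_{y_i}v\le Ce^{-\tau/2}$ on compact subsets of $\{y_i>0\}$. In the limit, $\partial_{y_i}|\pi y|^2\le0$ for $y_i>0$. Evaluating at $y=e_i$ gives $\pi e_i=0$ for all $i$, which contradicts $\pi\ne0$.

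So $v$ decays exponentially. By interpolation and \eqref{Jv}, there is $\gamma>0$ such that $J_i=O(e^{-\gamma\tau})$ on every compact set.

Now choose $i$ with $a_i>0$. For small $a$ the flow is still smooth at scale $\eta$, and there $J_i>0$ for $y_i>0$ by (iii). From that scale on, it is a smooth graph over $\{|y|\le2\}$. So by \eqref{Jsign} and the strong maximum principle, $J_i$ is positive on any given compact subset of $\{y_i>0\}$ for all large $\tau$. By \eqref{jacobi}, it solves a linear equation whose coefficients converge locally smoothly to those of
\[
\partial_\tau J=\cL_0J,\qquad\cL_0=\Delta-\tfrac12y\cdot\partial_y+\tfrac12 .
\]

The Dirichlet ground state of $\cL_0$ on $\{y_i>0\}$ is $y_i$, with eigenvalue $0$. Hence there is a smooth domain $\Omega\Subset\{y_i>0\}$ whose principal Dirichlet eigenfunction $\varphi>0$ has eigenvalue greater than $-\gamma/2$. Let $\tilde\varphi=\varphi+\kappa\varphi^2$ with $\kappa>0$ small. Since $\nabla\varphi\ne0$ on $\partial\Omega$, we have $(\cL_0+\gamma/2)\tilde\varphi>0$ on $\overline\Omega$. Thus $e^{-\gamma\tau/2}\tilde\varphi$ is a subsolution of the equation for $J_i$ when $\tau$ is large. It follows that $J_i\ge C^{-1}e^{-\gamma\tau/2}\tilde\varphi$, which contradicts the decay of $J_i$.
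\end{proof}

\textbf{Normalization.} Let $\Theta_*=\frac12(\Theta_m+\Theta_{m+1})$. For small $a\ne0$, Claim \ref{claim-drop} (density drop) and monotonicity give a unique $r_\xi>0$ with
\begin{equation}\label{normal}
r_\xi+\int_1^2\Theta_\xi(\lambda r_\xi)\,d\lambda=\Theta_* .
\end{equation}
It is continuous in $\xi$, and by \eqref{upper} it tends to $0$ as $a\to0$. Put $\hat\cN^\xi=r_\xi^{-1}\cN^\xi$.

\begin{claim}[limits]\label{claim-limits}
Consider a sequence $\xi=(a,x)\in\mathcal X$ with $0\ne a\to0$, and scales $r\ge r_\xi$ with $r\to0$, such that $r^{-1}\cN^\xi$ converges to a flow $\cN^\infty$.
\begin{enumerate}[(a)]
\item $\cN^\infty\in\Ov^{d,D}$, and $Q=Q(\cN^\infty)$ is diagonal. If $a_i=0$ along the sequence, then $Q_{ii}=0$.
\item Suppose that $r=r_\xi$. Then $Q\ne0$. If $\xi'=(a,x')\in\mathcal X$ is a second sequence with the same $a$, then every limit of $\hat\cN^{\xi'}$ is a dilation of $\cN^\infty$.
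\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-limits}]
By \eqref{upper} and \eqref{normal}, the blowdown of $\cN^\infty$ has density in $[\Theta_*,\Theta_m]$. So it is a multiplicity one cylinder of density $\Theta_m$, and by Claim \ref{claim-neck} its axis is $\R^D$. The flow $\cN^\infty$ is empty for $t>0$ and contains the origin in its support. Hence $\cN^\infty\in\Ov^{d,D}$, by Theorem \ref{thm-BL} (classification). The reflection symmetries make $Q$ diagonal. If $a_i=0$, then the rotations generated by $V_i$ become translations in the direction $y_i$ in the limit, so $Q_{ii}=0$. This proves (a).

In (b), the normalization \eqref{normal} shows that $\cN^\infty$ is not the cylinder. So $Q\ne0$, and the density of $\cN^\infty$ at the origin is at most $\Theta_{m+1}$.

Next, $|x-x'|=o(r_\xi)$. Otherwise we could apply (a) with the scales $\max\{r_\xi,|x-x'|\}$. The limit would contain a nonzero point of $P$ in its support at time $0$, contrary to Theorem \ref{thm-BL}(c).

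Therefore $r_\xi^{-1}\cN^{\xi'}\to\cN^\infty$. If $r_{\xi'}/r_\xi\to0$ along a subsequence, then all density ratios of $\cN^\infty$ at the origin would be at least $\Theta_*$, which is false. Exchanging $\xi$ and $\xi'$, we see that $r_\xi$ and $r_{\xi'}$ are comparable. This proves (b).
\end{proof}

\textbf{Filling the simplex.} Let $\mathcal Z$ be the set of all limits of $\hat\cN^\xi$ as $a\to0$. It is closed. By Claim \ref{claim-limits} (limits),
\[
F=\frac{(Q_{11},\dots,Q_{kk})}{\operatorname{tr}Q}
\]
is a continuous map from $\mathcal Z$ to the closed standard simplex. By Tietze's theorem, it extends to a continuous map from the space of all flows to that simplex.

Let $\alpha=(\alpha_1,\dots,\alpha_k)$ be an interior point of the simplex. For small $\eps>0$, define closed subsets of $\{a\in[0,\infty)^k:\sum a_i=\eps\}$ by
\[
C_i=\big\{a:\ F_i(\hat\cN^{(a,x)})\ge\alpha_i\ \text{ for some $x$ with }(a,x)\in\mathcal X\big\}.
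\]
Since $\sum F_i=\sum\alpha_i$, every $a$ lies in some $C_i$. For small $\eps$, Claim \ref{claim-limits}(a) shows that $a\in C_i$ implies $a_i>0$. So by the Knaster--Kuratowski--Mazurkiewicz lemma, the sets $C_i$ have a common point.

This gives $\xi^1,\dots,\xi^k\in\mathcal X$, all with the same $a$, such that $F_i(\hat\cN^{\xi^i})\ge\alpha_i$. Let $\eps\to0$ along a subsequence. By Claim \ref{claim-limits}(b), the $k$ limits differ by dilations, so $F$ takes the same value on all of them. This value satisfies $F_i\ge\alpha_i$ for all $i$, and hence equals $\alpha$.

Dilating, and using the continuity of $Q^{-1}$, we obtain as limits all elements of $\Ov^{d,D}$ with $Q=\operatorname{diag}(q_1,\dots,q_k,0,\dots,0)$ and $q_i\ge0$. Finally, if $\cO\in\Ov^{n,k}$, then by Theorem \ref{thm-BL} the product $\R^{D-k}\times\cO$ lies in $\Ov^{d,D}$, and its matrix has rank at most $k$. So it is a rotation of one of these elements.
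\end{proof}

\section{Limit flows and selfsimilarity}\label{sec-main}

We now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm-unstable}]
Apply Theorem \ref{thm-prescribed} (existence with prescribed limit flows), with $G$ trivial and with $\beta>0$ less than all positive eigenvalues of $L$. Then $\dim E$ is the Morse index. If a solution of \eqref{eq-g} decays at a rate $\beta'\in(0,\beta)$, then by \eqref{eq-linear} it decays at the rate $\min\{2\beta',\beta\}$. So, after a shift in $\tau$, every exponentially decaying solution has $\|g\|_\beta<\infty$.
\end{proof}

For the low dimensional statements, let $\mathbb T\subset\R^3$ be Angenent's shrinking torus \cite{An}. We use coordinates $x=(y,\rho,x_3)$, with $\rho=R\cos\vartheta$ and $y=R\sin\vartheta$. As found in \cite{Be},
\begin{equation}\label{BK}
L\phi_*=\phi_*\qquad\text{for}\qquad\phi_*=R^{-1}e^{|x|^2/4}\cos\vartheta .
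\end{equation}
We include the computation. Let $h=\log R-|x|^2/4$, and let primes denote arclength derivatives along the profile curve. The shrinker equation says that the curvature of the profile is $\kappa=-\partial_\nu h$. Hence $h''=\kappa^2-\frac12-(R'/R)^2$. Since $\nu_R^2=1-R'^2$, we get
\[
L(f\cos\vartheta)=\Big(f''+h'f'+\Big(\kappa^2+\frac12+\frac{\nu_R^2-1}{R^2}\Big)f\Big)\cos\vartheta=\big((f'+h'f)'+f\big)\cos\vartheta .
\]
Taking $f=e^{-h}$ gives \eqref{BK}.

\begin{proof}[Proof of Theorem \ref{thm-nonsoliton}]
Let $\Sigma=\mathbb T$ and $K=n-2$, and let $\mu$ be the largest integer eigenvalue of $L$. If $\mu=1$, take $\phi=\phi_*$. Otherwise take any eigenfunction $\phi$ with eigenvalue $\mu$. In both cases $\phi$ is not a multiple of $H$. Let $M_t$ be the flow given by Proposition \ref{prop-approx}(b) (approximate solutions) and Proposition \ref{prop-shadow} (shadowing), with an admissible $b$.

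Let $0\ne z_i\to0$ and $t_i=-T(z_i)$. Dilate the flow by $|t_i|^{-1/2}$ about the point $(z_i,0)$ at time $0$. In the new variables, both $T/s$ and $\zeta$ tend to $e^\tau:=1/(1-t)$. By \eqref{concl} and \eqref{ubarb}, a subsequence converges locally smoothly to a flow $M_t[g]$ with $T\equiv1$, where
\begin{equation}\label{glimit}
g=\delta e^{\mu\tau}\phi+\sum_{j\ge2}e^{j\mu\tau}h_j+O(e^{b\tau})
\end{equation}
uniformly on $\R^K\times\Sigma$.

Let $w$ be the difference of $g$ and one of its translates along $\R^K$. Then $w=O(e^{b\tau})$. By \eqref{eq-diff}, \eqref{eq-A} and the maximum principle, $e^{-(b_0-2)\tau}\sup|w|$ is nonincreasing. Hence $w=0$, and the limit has the form $\R^K\times N_t$. Centering instead at points $x_i\in M_{t_i}$ over $z_i$ only translates the limit.

Suppose that this flow is selfsimilar. Since $N_t/\sqrt{1-t}\to\Sigma$ as $t\to-\infty$, every $N_t$ is then similar to $\Sigma$. By uniqueness of the flow, $N_t=x_*+\sqrt{t_*-t}\,\Sigma$ for some $x_*$ and $t_*$. This gives $g=e^{\tau/2}\langle x_*,\nu\rangle+O(e^\tau)$, so $x_*=0$ by \eqref{glimit}. Then either $g\equiv0$, or $t_*\ne1$ and $g=(t_*-1)e^\tau H+O(e^{2\tau})$. Both cases contradict \eqref{glimit}, because $b>\mu$ and $\phi$ is not a multiple of $H$.
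\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ovals}]
Apply Theorem \ref{thm-unstable} (realization of unstable manifolds) to the shrinker from Proposition \ref{prop-tubes} (collapsing tubes), and let $\cM$ be a continuation of the resulting flow. By Lemma \ref{lem-product}(b), for each small $a$ the whole flow $\R^K\times\cN^a$, including its singular times, is a limit flow of $\cM$ at the origin.

Put $\ell=K+D-k$. By \eqref{closed} and Proposition \ref{prop-ovals} (ovals from tubes), a rotation of $\R^\ell\times\cO$ is a limit flow for every $\cO\in\Ov^{n,k}$. By Theorem \ref{thm-BL}(a), \eqref{closed} and the compactness of the rotation group, the same holds for every ancient flow with blowdown $\R^k\times S^{n-k}$.

It remains to obtain $\ell=2$ for $n=2$. We take $\Sigma=\mathbb T$, and in Section \ref{sec-tubes} we put
\[
D=k=m=1,\quad G_0=O(2),\quad\cW_1=\{y>0\},\quad P_+=\{y=0,\ \rho>0\}.
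\]
Define $g_a$ by \eqref{ga}, with $\mu_1=1$ and with $a\phi_*$ in place of $\varphi_1Y_a$. Here $\mu_0>1$, because $\phi_*$ changes sign. Since $V_1\phi_*=-yR^{-2}e^{|x|^2/4}$, property (iii) of Proposition \ref{prop-tubes} follows as before.

The flow $\cN^0$ is rotationally symmetric, and from time $-1$ on it lies strictly inside $\sqrt{-t}\,\mathbb T$. So it becomes singular at a negative time, away from the axis. Its tangent flows there split off a line, and by \cite{BK} they are smooth, embedded and of multiplicity one. By \cite{AL} they are round cylinders. Since the profile curve is connected, it shrinks to a round point. This is (ii), and (i) follows as before. Thus Proposition \ref{prop-ovals} holds for this family.

Finally, apply Theorem \ref{thm-prescribed}, with $G$ generated by $y\mapsto-y$ and with $\beta$ just below $1$. The $G$-invariant eigenspaces are spanned by functions $f\cos j\vartheta$, where $f$ is a function on the profile curve. For $j=1$, the positive function $f=R^{-1}e^{|x|^2/4}$ shows that the top eigenvalue is $1$ and is simple. Consequently, for $j\ge2$ all eigenvalues are less than $1$.

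For $j=0$, recall that the profile curve is analytic and convex \cite{An}; see also \cite[Section 2]{DN}. So the eigenfunction $\nu_3$, which has eigenvalue $\frac12$, has exactly two zeros on it. By Sturm's oscillation theorem, at most two eigenvalues, counted with multiplicity, exceed $\frac12$. They belong to $\varphi_0$ and $H$. Hence $E=\operatorname{span}\{\varphi_0,H,\phi_*\}$, and $\ell=K=2$.
\end{proof}

\end{document}
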